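\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathbb O}
\newcommand{\Ss}{\mathbb S}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Dp}{\mathfrak D}
\newcommand{\g}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb Z)}

\title[LOCALIZED PERIODS AND THE BROADHURST--KREIMER BOUND]{LOCALIZED PERIOD
POLYNOMIALS AND THE BROADHURST--KREIMER BOUND IN ALL DEPTHS, WITH
POLYLOGARITHMIC LOSS}
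\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks
\begin{document}
\begin{abstract}
The Broadhurst--Kreimer conjecture expresses the dimension of the span of the
multiple zeta values of weight $N$ and depth at most $r$ through the numbers
$\dim S_k$ of cusp forms of level one. We prove that its formula is an upper
bound in every depth at once, provided that at most $140(\log N)^2$ cusp forms
are omitted in each weight $k\le N$. Consequently the conjectured dimension
itself is an upper bound up to a factor $1+O(r^2(\log N)^2/N)$, uniformly for
$r\le\sqrt N/\log N$.

The analytic input is a localization theorem. On a subspace of polylogarithmic
codimension, the even period polynomials carry nearly all of their $L^2$ mass
on the arc of the unit circle bounding the standard fundamental domain, and on
its negative. These arcs define a graph without triangles. Overlapping period
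relations therefore meet at an angle of almost $\pi/3$, and the Jones--Wenzl
recursion shows that they impose the expected number of conditions in all
depths.

Finally, Lam's full-spark theorem for periods gives the conjectured upper bound
with no omission, in every depth, for all weights $N\le62$.
\end{abstract}
\maketitle

\section{Introduction}
For positive integers $n_1,\ldots,n_j$ with $n_j\ge2$, put
\[
\zeta(n_1,\ldots,n_j)=\sum_{0<m_1<\cdots<m_j}m_1^{-n_1}\cdots m_j^{-n_j}.
\]
The weight of this multiple zeta value is $n_1+\cdots+n_j$ and its depth is $j$.
Let $\Zc_{N,r}$ be the $\Q$-span of those of weight $N$ and depth at most $r$.
Let $S_k$ be the space of cusp forms of weight $k$ for $\SL$, and set
\[
\EE=\frac{s^2}{1-s^2},\qquad \OO=\frac{s^3}{1-s^2},\qquad
\Ss=\sum_k(\dim S_k)s^k=\frac{s^{12}}{(1-s^4)(1-s^6)}.
\]
For an integer $\delta\ge0$ define
\begin{equation}\label{eq:b}
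\sum_{N,r\ge0}b_\delta(N,r)s^Nt^r
=\frac{1+\EE t}{1-\OO t+s^{12\delta}\Ss\,(t^2-t^4)},
\qquad B_\delta(N,r)=\sum_{j\le r}b_\delta(N,j).
\end{equation}
The dimension formula for $S_k$ gives
\begin{equation}\label{eq:shift}
s^{12\delta}\Ss=\sum_k\max(0,\dim S_k-\delta)\,s^k,
\end{equation}
so $\delta$ is the number of cusp forms omitted in each weight. Broadhurst and
Kreimer \cite{BK} conjectured that $\dim\Zc_{N,r}=B_0(N,r)$. The lower bound in
this conjecture contains open transcendence problems. The upper bound asserts the
existence of relations, and it is the subject of this paper.

Each cusp form is known to give a quadratic relation in the depth-graded motivic
Lie algebra, whose coefficients are its even periods. In depth $r$ such a
relation can be placed in $r-1$ positions. The difficulty is to show that
relations placed in overlapping positions are independent. This is an
independence problem for periods that involves all weights $k$ at the same time.
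We solve it, uniformly in $r$, for all but polylogarithmically many cusp forms of
each weight.

\begin{theorem}[All-depth bound]\label{thm:main}
Let $N\ge12$ and $\delta=\lfloor140(\log N)^2\rfloor$. Then, for every $r\ge1$,
\[
\dim_\Q\Zc_{N,r}\le B_\delta(N,r).
\]
\end{theorem}

Since $\dim S_k$ is about $k/12$, the omitted forms are a vanishing proportion
as soon as $k/(\log N)^2\to\infty$. To measure their effect, put
\[
\alpha=\frac{3+\sqrt3}6,\qquad \beta=\frac{3-\sqrt3}6,\qquad
c_j=\sum_{i=0}^j\alpha^{j-i}\beta^i,
\]
and, for $r\ge1$ and $n=\lfloor(N-r)/2\rfloor$,
\begin{equation}\label{eq:m}
m(N,r)=\binom{n+r-1}{r-1}\cdot
\begin{cases}c_r,&N\equiv r\pmod2,\\ c_{r-1},&N\not\equiv r\pmod2.\end{cases}
\end{equation}

\begin{theorem}[Uniform comparison with the conjecture]\label{thm:uniform}
As $N\to\infty$, uniformly for $1\le r\le\sqrt N/\log N$, one has
$B_0(N,r)=(1+O(r^2/N))\,m(N,r)$ and
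\begin{equation}\label{eq:uniform}
\dim_\Q\Zc_{N,r}\le
\left(1+O\!\left(\frac{r^2(\log N)^2}{N}\right)\right)B_0(N,r).
\end{equation}
Moreover there is an absolute constant $C$ such that, for $N\ge12$ and
$1\le r\le N/4$,
\begin{equation}\label{eq:wide}
\dim_\Q\Zc_{N,r}\le C\exp\!\left(\frac{Cr^2(\log N)^2}{N}\right)m(N,r).
\end{equation}
\end{theorem}

\begin{theorem}[Exact bound through weight $62$]\label{thm:exact}
For $2\le N\le62$ and every $r\ge1$, one has $\dim_\Q\Zc_{N,r}\le B_0(N,r)$.
\end{theorem}

All three theorems are proved for motivic multiple zeta values, and pass to the
real numbers through the period map.

The first two rest on a property of period polynomials. Let $P_k$ be the complex
space of restricted even period polynomials $p(x,y)$ of weight $k$, recalled in
Section~\ref{sec:count}. Let $\TT$ be the unit circle, give $\TT^2$ its Haar
probability measure, and put
\begin{equation}\label{eq:Gamma}
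\Gamma=\{(x,y)\in\TT^2:\ |x-y|>1\ \text{and}\ |x+y|>1\}.
\end{equation}
Thus $(x,y)\in\Gamma$ exactly when one of $\pm x/y$ lies on the open arc from
$e^{\pi i/3}$ to $e^{2\pi i/3}$. Call $p$ \emph{$\varepsilon$-localized} if
\begin{equation}\label{eq:loc}
\int_{\TT^2\setminus\Gamma}|p|^2\le\varepsilon^2\int_{\TT^2}|p|^2.
\end{equation}

\begin{theorem}[Localization of period polynomials]\label{thm:loc}
Let $k\ge12$ be even and $0<\varepsilon<1$. There is a subspace of $P_k$, of
codimension at most
\[
2\left\lceil\log_4\frac{6k}{\varepsilon^2}\right\rceil
\left\lceil\log_{3/2}\frac{6k}{\varepsilon^2}\right\rceil,
\]
all of whose elements are $\varepsilon$-localized.
\end{theorem}

These results fall short of the conjectured upper bound, which is
Theorem~\ref{thm:main} with $\delta=0$ for every $N$. We also prove no lower
bound, even motivically. The constant $140$ has not been optimized, and with it
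the cuspidal term of Theorem~\ref{thm:main} first contributes when $N$ is
about $3\cdot10^5$.

\subsection{Relation to earlier results}
When the depth is ignored, the upper bound is the theorem of Goncharov and
Terasoma \cite{DG,Terasoma}. With the depth included, it is due to Zagier in
depth two and to Goncharov in depth three; see \cite{GKZ,Goncharov,IKZ}.
Goncharov's method passes through the cohomology of $\mathrm{GL}_r(\mathbb Z)$
and treats one depth at a time. The cohomology relevant to depth four was
computed by Horozov \cite{Horozov}. The data mine \cite{BBV} establishes the
conjectured reductions in all depths through weight $22$. We know of no bound in
the literature that approaches the conjectured one in arbitrary depth.

The quadratic relations were found by Ihara and Takao; see
\cite{GKZ,Goncharov,Schneps}. Brown \cite{BrownDepth} built on them a homological
explanation of the conjecture, and Proposition~\ref{prop:count} is an
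unconditional, one-sided form of his count. Enriquez and Lochak \cite{EL} showed
that part of Brown's conjecture amounts to the Koszul property of the algebra
defined by these relations. The expected Hilbert series of that algebra says that
the relations are \emph{strongly free} in the sense of Anick \cite{Anick}. For
Brown's matrices of totally odd values, Tasaka \cite{Tasaka} proved the predicted
upper bound in depth four, and depth five is treated conditionally in
\cite{DMNW}. Corollary~\ref{cor:odd} gives a bound in all depths.

The recursion in Section~\ref{sec:angles} is that of Jones and Wenzl
\cite{Wenzl}, with the Temperley--Lieb relation weakened to an inequality. For
its use with a single quadratic relation, see \cite{HN}. The logarithms in
Theorem~\ref{thm:loc} are analogous to those in time and frequency limiting
\cite{LW}. The new steps are the localization of period polynomials and the
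observation that $\Gamma$ supplies exactly the angle that this recursion needs.

Our starting point was Lam's theorem \cite{Lam} that any $\dim S_k$ periods in a
half-range are linearly independent; see also Wang \cite{Wang}. It is the
modular input to Theorem~\ref{thm:exact}.

\section{Period polynomials, motivic relations, and a counting principle}
\label{sec:count}
For even $k$, let $P_k$ be the space of homogeneous $p\in\CC[x,y]$ of degree
$k-2$ that are even in each variable, are divisible by $x^2y^2$, and satisfy
\begin{equation}\label{eq:period}
p(x,y)+p(y,x)=0,\qquad p(x,y)+p(x-y,x)+p(-y,x-y)=0.
\end{equation}
Write $k=2n+2$ and $\rho_u(f)=\int_0^{i\infty}f(z)z^u\,dz$. By the
Eichler--Shimura theorem (see \cite{KZ}), the map
\begin{equation}\label{eq:ES}
S_k\longrightarrow P_k,\qquad
f\longmapsto\sum_{a=1}^{n-1}\binom{2n}{2a}\rho_{2a}(f)\,x^{2n-2a}y^{2a},
\end{equation}
is an isomorphism. Put $P=\bigoplus_kP_k$.

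Let $V$ be the complex vector space with basis $v_1,v_2,\ldots$, where $v_a$ has
weight $2a+1$. Its tensor algebra $T=\bigoplus_jT_j$, with $T_j=V^{\otimes j}$,
is graded by weight and by length. In Hilbert series these are marked by $s$ and
$t$. We identify
\[
v_{a_1}\cdots v_{a_j}\quad\text{with}\quad x_1^{2a_1}\cdots x_j^{2a_j}.
\]
Then $P_k$ lies in the weight $k$ part of $T_2$. The inclusion
$T_j\subset L^2(\TT^j)$ gives an inner product for which the words are
orthonormal. Components of different weights are orthogonal and
finite-dimensional, so orthogonal complements and projections may be taken
weight by weight.

Grade $\Q\langle e_0,e_1\rangle$ by word length, also called weight, and let
$\Dp^d$ be the span of the words containing $e_1$ at least $d$ times. The algebra
$\Hc$ of motivic multiple zeta values is a graded quotient of the graded dual of
$\Q\langle e_0,e_1\rangle$. Its own graded dual $\Hc^\vee$ is therefore a subspace
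of $\Q\langle e_0,e_1\rangle$. Let $\Hc_{N,r}\subset\Hc_N$ be the annihilator of
$\Hc^\vee_N\cap\Dp^{r+1}$. It contains the motivic multiple zeta values of weight
$N$ and depth at most $r$, so the period map gives
\begin{equation}\label{eq:motivic}
\dim\Zc_{N,r}\le\dim\Hc_{N,r}
=\dim\bigl(\Hc_N^\vee/(\Hc_N^\vee\cap\Dp^{r+1})\bigr).
\end{equation}
We use the following known facts, and nothing else, about motives.

\begin{theorem}[Motivic input]\label{thm:input}
The motivic Lie algebra $\g$ is a graded space of Lie polynomials in $e_0,e_1$.
Under the Ihara bracket it is freely generated by elements
$\sigma_{2a+1}\equiv(\operatorname{ad}e_0)^{2a}e_1\pmod{\Dp^2}$ of weight
$2a+1$, for $a\ge1$. It acts on $\Q\langle e_0,e_1\rangle$, compatibly with the
weight, and the following statements hold.
\begin{enumerate}
\item An element of $\g\cap\Dp^d$ maps $\Dp^j$ into $\Dp^{j+d}$.
\item The subspace $\Hc^\vee$ is stable. It is generated as a $U(\g)$-module by
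one element $\tau_j$ in each even weight $2j\ge0$, and $\tau_j\in\Dp^1$ for
$j\ge1$.
\item If $\sum_{a<b}\lambda_{ab}(x^{2a}y^{2b}-x^{2b}y^{2a})\in P_k$ has rational
coefficients, then
$\sum_{a<b}\lambda_{ab}\{\sigma_{2a+1},\sigma_{2b+1}\}\in\Dp^4$.
\end{enumerate}
\end{theorem}

The description of $\g$ is due to Deligne--Goncharov and Brown
\cite{DG,BrownMT}. Statement (1) is read off from the formula for the linearized
Ihara action \cite[\S2]{BrownDepth}. Statement (2) is dual to the comodule
isomorphism $\Hc\cong U(\g)^\vee\otimes\Q[\zeta^{\mathfrak m}(2)]$ of
\cite[\S2.3]{BrownMT}, together with the vanishing of the iterated integrals
attached to $e_0^n$, $n\ge1$ \cite[\S2.4]{BrownMT}. Statement (3) combines the
Ihara--Takao relation in depth two with the parity theorem in depth three; see
\cite{BrownDepth} and the introduction of \cite{BrownZeta}. The space $P_k$ is
defined over $\Q$. We extend scalars to $\CC$ and identify $U(\g)\otimes\CC$ with
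$T$ by $\sigma_{2a+1}\mapsto v_a$.

\begin{proposition}[Counting principle]\label{prop:count}
Let $R\subset P$ be a graded subspace with Hilbert series $R(s)$, and let $(R)$ be
the two-sided ideal that it generates in $T$. Suppose that $A\subset T$ is a
bigraded subspace with $A+(R)=T$, whose Hilbert series satisfies
\begin{equation}\label{eq:expected}
A(s,t)\equiv\frac1{1-\OO t+R(s)t^2}\pmod{s^{N+1}}.
\end{equation}
Then, for every $r$,
\[
\dim\Hc_{N,r}\le\sum_{j\le r}[s^Nt^j]\,
\frac{1+\EE t}{1-\OO t+R(s)(t^2-t^4)}.
\]
\end{proposition}
\begin{proof}
Choose homogeneous bases of $A$ and $R$, and consider the products
\[
\pi=a_0p_1a_1\cdots p_ia_i\qquad(i\ge0),
\]
where the $a_\nu$ and $p_\nu$ run through these bases. They span $T$, by
induction on the length. Indeed, a homogeneous element of $T$ is an element of
$A$ plus a sum of terms $upu'$ with $p\in R$, and $u,u'$ have smaller length.

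Define the cost of $\pi$ to be $4i$ plus the sum of the lengths of the $a_\nu$.
By Theorem~\ref{thm:input}(1) and (3), a product of cost $c$ maps $\Dp^j$ into
$\Dp^{j+c}$. By (2), the elements $\pi\tau_j$ span $\Hc^\vee\otimes\CC$. Give
$\pi\tau_j$ the cost $c$ if $j=0$, and the cost $c+1$ if $j\ge1$. Those of cost
greater than $r$ lie in $\Dp^{r+1}$. By \eqref{eq:motivic}, $\dim\Hc_{N,r}$ is
therefore at most the number of expressions $\pi\tau_j$ of weight $N$ and cost at
most $r$.

The generating series of these expressions, by weight and cost, is
\[
(1+\EE t)\sum_{i\ge0}A(s,t)^{i+1}\bigl(R(s)t^4\bigr)^i
=\frac{1+\EE t}{A(s,t)^{-1}-R(s)t^4}.
\]
Substituting \eqref{eq:expected} proves the proposition.
\end{proof}

\section{Angles between overlapping relations}\label{sec:angles}
The two lemmas of this section do not involve modular forms. The first derives
the Hilbert series in \eqref{eq:expected} from one inequality in length three.
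The second derives that inequality from localization.

\begin{lemma}[Jones--Wenzl recursion]\label{lem:JW}
Let $R\subset T_2$ be a graded subspace and let $L\ge3$ be an integer. Suppose
that
\begin{equation}\label{eq:angle}
|\langle\xi,\eta\rangle|\le c\,\|\xi\|\,\|\eta\|
\quad(\xi\in R\otimes V,\ \eta\in V\otimes R),
\qquad c=\frac1{2\cos(\pi/L)}.
\end{equation}
Then the orthogonal complement $A$ of $(R)$ in $T$ satisfies
\[
A(s,t)\equiv\frac1{1-\OO t+R(s)t^2}\pmod{t^L}.
\]
\end{lemma}
\begin{proof}
Let $A_j=A\cap T_j$, and let $Q_j$ be the orthogonal projection of $T_j$ onto
$A_j$. Then $A_0=\CC$, $A_1=V$, and for $j\ge1$
\[
A_{j+1}=(A_j\otimes V)\cap(T_{j-1}\otimes R)^\perp.
\]
A vector of $A_j\otimes V$ lies in $A_{j-1}\otimes T_2$. It is therefore
orthogonal to $T_{j-1}\otimes R$ exactly when it is orthogonal to
$A_{j-1}\otimes R$. This gives an orthogonal decomposition
\begin{equation}\label{eq:decomp}
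A_j\otimes V=A_{j+1}\oplus U_j,\qquad U_j=(Q_j\otimes1)(A_{j-1}\otimes R).
\end{equation}

Put $\vartheta=\pi/L$ and, for $1\le j\le L-2$,
\[
\mu_j=\frac{\sin((j+1)\vartheta)}{2\cos\vartheta\,\sin(j\vartheta)}>0.
\]
Then $\mu_1=1$ and $\mu_{j+1}=1-c^2/\mu_j$. We claim that, for $1\le j\le L-2$,
\begin{equation}\label{eq:lower}
\|(Q_j\otimes1)\xi\|^2\ge\mu_j\|\xi\|^2\qquad(\xi\in A_{j-1}\otimes R).
\end{equation}
For $j=1$ this holds because $Q_1=1$. Assume it for some $j\le L-3$, and let
$\xi\in A_j\otimes R$. By \eqref{eq:decomp} we have an orthogonal sum
\[
\xi=(Q_{j+1}\otimes1)\xi+u,\qquad u\in U_j\otimes V.
\]
Write $u=(Q_j\otimes1\otimes1)\eta$ with $\eta\in A_{j-1}\otimes R\otimes V$.
The induction hypothesis, applied to the coefficient of each last letter, gives
$\|u\|^2\ge\mu_j\|\eta\|^2$.

Now $\xi\in T_{j-1}\otimes V\otimes R$ and $\eta\in T_{j-1}\otimes R\otimes V$.
Expand both in the words of $T_{j-1}$, and apply \eqref{eq:angle} and the
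Cauchy--Schwarz inequality. Since $Q_j\otimes1\otimes1$ fixes $\xi$, we obtain
\[
\|u\|^2=|\langle\xi,u\rangle|=|\langle\xi,\eta\rangle|
\le c\|\xi\|\|\eta\|\le c\mu_j^{-1/2}\|\xi\|\|u\|.
\]
Hence $\|(Q_{j+1}\otimes1)\xi\|^2=\|\xi\|^2-\|u\|^2\ge\mu_{j+1}\|\xi\|^2$, which
proves the claim.

By \eqref{eq:lower}, the weight-preserving surjection
$A_{j-1}\otimes R\to U_j$ is injective. Thus \eqref{eq:decomp} gives
\[
A_{j+1}(s)=\OO\,A_j(s)-R(s)A_{j-1}(s)\qquad(1\le j\le L-2).
\]
This is the asserted congruence.
\end{proof}

\begin{lemma}[Angle of localized relations]\label{lem:triangle}
Let $R\subset T_2$ be a graded space of antisymmetric polynomials whose
homogeneous elements are all $\varepsilon$-localized. Then
\[
|\langle\xi,\eta\rangle|\le\left(\tfrac12+2\varepsilon\right)\|\xi\|\,\|\eta\|
\qquad(\xi\in R\otimes V,\ \eta\in V\otimes R).
\]
\end{lemma}
\begin{proof}
The set $\Gamma$ is invariant under $(x,y)\mapsto(\lambda x,\lambda y)$ for
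$\lambda\in\TT$. Homogeneous polynomials of different degrees are therefore
orthogonal on $\TT^2\setminus\Gamma$, and \eqref{eq:loc} holds for every
$p\in R$. Put
\[
\xi_0=\mathbf 1_\Gamma(x_1,x_2)\,\xi,\qquad
\eta_0=\mathbf 1_\Gamma(x_2,x_3)\,\eta.
\]
Applying \eqref{eq:loc} with the remaining variable fixed, and then integrating,
gives $\|\xi-\xi_0\|\le\varepsilon\|\xi\|$ and
$\|\eta-\eta_0\|\le\varepsilon\|\eta\|$. Also $\|\xi_0\|\le\|\xi\|$ and
$\|\eta_0\|\le\|\eta\|$. It suffices to prove
\begin{equation}\label{eq:half}
|\langle\xi_0,\eta_0\rangle|\le\tfrac12\|\xi_0\|\,\|\eta_0\|.
\end{equation}
Since $\Gamma$ is symmetric, $\xi_0$ is antisymmetric in its first two variables
and $\eta_0$ in its last two.

A pair $(x,y)$ belongs to $\Gamma$ exactly when both angles between the real lines
spanned by $x$ and $y$ exceed $\pi/3$. Three lines through the origin have
consecutive angles with sum $\pi$. Hence $\Gamma$, viewed as a graph on $\TT$,
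contains no triangle. Any three distinct points of $\TT$ can thus be named
$x,y,z$ in such a way that $(x,z)\notin\Gamma$. The values of $\xi_0$ and
$\eta_0$ at their six orderings then have the form
\[
\begin{array}{c|cccccc}
&(x,y,z)&(y,x,z)&(x,z,y)&(z,y,x)&(y,z,x)&(z,x,y)\\ \hline
\xi_0&a&-a&0&b&-b&0\\
\eta_0&a'&0&-a'&b'&0&-b'
\end{array}
\]
The inner product of the two rows is $a\overline{a'}+b\overline{b'}$. Their
squared norms are $2(|a|^2+|b|^2)$ and $2(|a'|^2+|b'|^2)$. So the inner product
has modulus at most half the product of the norms. Haar measure on $\TT^3$ is
invariant under permutations, and a further application of Cauchy--Schwarz gives
\eqref{eq:half}.
\end{proof}

\section{Localization of period polynomials}
Outside $\Gamma$, the three-term relation expresses the values of a period
polynomial on the unit circle through its values inside the disc. Those interior
values can be made small by a few linear conditions.

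\begin{proof}[Proof of Theorem~\ref{thm:loc}]
For $p\in P_k$ put $f(z)=p(z,1)$. This is an even polynomial with the same
coefficients as $p$, and it has fewer than $k$ terms. Hence
\begin{equation}\label{eq:sup}
M:=\max_{|z|\le1}|f(z)|\le\sqrt k\,\|p\|.
\end{equation}
Setting $(x,y)=(z,1)$ in \eqref{eq:period}, and using antisymmetry, evenness and
homogeneity, gives
\[
f(z)=f(z-1)-z^{k-2}f(z^{-1}-1).
\]
With $\gamma(\varphi)=e^{i\varphi}-1$, it follows that
\[
|f(e^{i\varphi})|\le|f(\gamma(\varphi))|+|f(\gamma(-\varphi))|.
\]
On $\TT^2$ we have $|p(x,y)|=|f(x/y)|$. Moreover $(x,y)\notin\Gamma$ exactly when
$x/y=\pm e^{i\varphi}$ with $|\varphi|\le\pi/3$. As $f$ is even,
\begin{equation}\label{eq:inside}
\int_{\TT^2\setminus\Gamma}|p|^2
=\frac1\pi\int_{-\pi/3}^{\pi/3}|f(e^{i\varphi})|^2\,d\varphi
\le\frac4\pi\int_{-\pi/3}^{\pi/3}|f(\gamma(\varphi))|^2\,d\varphi.
\end{equation}

The curve in the last integral lies in the closed unit disc and meets the circle
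transversally at its two ends. Precisely, for $0\le h\le\pi/3$,
\begin{equation}\label{eq:distance}
\begin{split}
1-\left|\gamma\bigl(\pm(\tfrac\pi3-h)\bigr)\right|
&=1-2\sin\left(\tfrac\pi6-\tfrac h2\right)\\
&=\int_0^h\cos\left(\tfrac\pi6-\tfrac u2\right)du\ge\frac{\sqrt3}2\,h.
\end{split}
\end{equation}
Let $\ell=\lceil\log_4(6k/\varepsilon^2)\rceil$ and
$J=\lceil\log_{3/2}(6k/\varepsilon^2)\rceil$, and put
\[
h_j=\frac\pi3\left(\frac23\right)^j,\qquad
z_j^\pm=\gamma\bigl(\pm(\tfrac\pi3-h_j)\bigr).
\]
Consider the subspace of those $p\in P_k$ for which $f$ vanishes to order at least
$\ell$ at every $z_j^\pm$ with $0\le j<J$. Its codimension is at most $2\ell J$.

Let $p$ lie in this subspace. By \eqref{eq:distance}, the disc of radius
$\sqrt3h_j/2$ about $z_j^\pm$ is contained in the closed unit disc. If
$h_{j+1}\le h\le h_j$, then $\gamma(\pm(\pi/3-h))$ is within $h_j/3$ of
$z_j^\pm$, and $h_j/3$ is less than half that radius. The Schwarz lemma therefore
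gives
\[
|f(\gamma(\varphi))|\le2^{-\ell}M\qquad(|\varphi|\le\pi/3-h_J).
\]
On the two remaining intervals, each of length $h_J$, we use the bound $M$. By
\eqref{eq:sup} and \eqref{eq:inside},
\[
\int_{\TT^2\setminus\Gamma}|p|^2
\le\frac{8k}3\left(4^{-\ell}+\left(\tfrac23\right)^J\right)\|p\|^2
\le\frac89\,\varepsilon^2\|p\|^2.
\]
Thus $p$ is $\varepsilon$-localized.
\end{proof}

\section{Strongly free relations and the all-depth bound}
\begin{theorem}[Strong freeness through weight $N$]\label{thm:free}
Let $N\ge12$ and $\delta=\lfloor140(\log N)^2\rfloor$. There are subspaces
$R_k\subset P_k$ of dimension $\max(0,\dim S_k-\delta)$, for $k\le N$, such that
the Hilbert series of $T/(R)$, with $R=\bigoplus_{k\le N}R_k$, is congruent to
\[
\frac1{1-\OO t+s^{12\delta}\Ss\,t^2}\pmod{s^{N+1}}.
\]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:loc} with $\varepsilon=N^{-2}$. For $k\le N$ we have
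\[
\log(6k/\varepsilon^2)\le\log(6N^5)\le5.73\log N.
\]
Since $\log N\ge\log12$, the two ceilings in that theorem are at most
$4.6\log N$ and $14.6\log N$. The codimension is therefore at most $\delta$.
Choose $R_k$ of the stated dimension inside the localized subspace.

Next,
\[
\frac12+\frac2{N^2}\le\frac12+\frac{\pi^2}{4N^2}\le\frac1{2\cos(\pi/N)}.
\]
By Lemma~\ref{lem:triangle}, the hypothesis of Lemma~\ref{lem:JW} holds with
$L=N$. In both series of that lemma, a term $s^it^j$ can occur only if $i\ge3j$.
Their congruence modulo $t^N$ thus implies their congruence modulo $s^{N+1}$.
Finally $R(s)\equiv s^{12\delta}\Ss\pmod{s^{N+1}}$ by \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R$ from Theorem~\ref{thm:free}, and let $A$ be the orthogonal complement of
$(R)$. Proposition~\ref{prop:count} gives $\dim\Hc_{N,r}\le B_\delta(N,r)$ for
every $r$. Now use \eqref{eq:motivic}.
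\end{proof}

Let $\mathcal U\subset U(\operatorname{gr}_\Dp\g)$ be the subalgebra generated in
depth one. Brown's matrix $C_{N,r}$ \cite[\S10]{BrownDepth} pairs the products of
$r$ generators of $\mathcal U$, of total weight $N$, with the depth-graded motivic
multiple zeta values whose indices are odd and at least $3$. He conjectures that
its rank is $[s^Nt^r](1-\OO t+\Ss t^2)^{-1}$.

\begin{corollary}[Totally odd values]\label{cor:odd}
With $N$ and $\delta$ as in Theorem~\ref{thm:free}, for every $r$,
\[
\operatorname{rank}C_{N,r}\le\dim\mathcal U_{N,r}
\le[s^Nt^r]\,\frac1{1-\OO t+s^{12\delta}\Ss\,t^2}.
\]
\end{corollary}
\begin{proof}
The pairing factors through $\mathcal U_{N,r}$. By Theorem~\ref{thm:input}(3),
$\mathcal U\otimes\CC$ is a quotient of $T/(P)$, hence of $T/(R)$.
\end{proof}

\begin{remark}[Why the loss is polylogarithmic]
The recursion $\mu_{j+1}=1-c^2/\mu_j$ stays positive for all $j$ exactly when
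$c\le1/2$, and the graph $\Gamma$ gives precisely this critical value. An error
$\varepsilon$ in the angle can be tolerated for about $\varepsilon^{-1/2}$ steps.
Polynomial accuracy in $N$ therefore suffices for every depth, and
Theorem~\ref{thm:loc} supplies it at polylogarithmic cost. A nonzero polynomial
cannot vanish outside $\Gamma$, so this argument does not give $\delta=0$.
\end{remark}

\section{Uniform asymptotics of the coefficients}
We compare $b_\delta$ and $b_0$ with the same main term \eqref{eq:m}.

\begin{lemma}\label{lem:coeff}
For $N\ge12$, $1\le r\le N/4$ and $\delta\ge0$,
\[
|b_\delta(N,r)-m(N,r)|\le2\,m(N,r)
\left(\exp\frac{46(\delta+1)r^2}{N}-1\right).
\]
\end{lemma}
\begin{proof}
Put $q=s^2$, $u=st$, $z=1/(1-q)$ and $w=uz$. For power series in $u$ and $q$,
write $F\preceq G$ if each coefficient of $F$ is bounded in modulus by the
corresponding coefficient of $G$. Let
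\[
\psi=s^{12\delta-2}\Ss=\sum_{i\ge0}\max(0,\dim S_{2i+2}-\delta)\,q^i.
\]
The series in \eqref{eq:b} is then $(1+sw)/D$, where
\[
D=1-w+u+u^2\psi-u^4\psi/q.
\]
With $n=\lfloor(N-r)/2\rfloor$, the number $b_\delta(N,r)$ is thus the coefficient
of $u^rq^n$ in $1/D$ if $N-r$ is even, and in $w/D$ if $N-r$ is odd.

Since $k/12-2\le\dim S_k\le k/12$ for even $k\ge2$, we have
$\psi-z^2/6\preceq(\delta+2)z$ and $\psi/q\preceq z^3$. Hence
\[
D=1-w+\frac{w^2}6-F,\qquad F\preceq u\bigl(1+(\delta+2)w+w^3\bigr).
\]
Put $H=(1-w+w^2/6)^{-1}=\sum_jc_jw^j$ and $G=(1-\alpha w)^{-1}$. The inequalities
$\alpha^j\le c_j\le2\alpha^j$ give $H\preceq2G$, and also
$wG\preceq\alpha^{-1}G$. It follows that $HF\preceq\lambda uG$ with
$\lambda=12(\delta+1)$, and so
\begin{equation}\label{eq:majorant}
\frac1D-H=\sum_{j\ge1}H(HF)^j\preceq2\sum_{j\ge1}(\lambda u)^jG^{j+1}.
\end{equation}
The coefficient of $u^rq^n$ on the right is
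\[
2\sum_{j=1}^r\binom rj\lambda^j\alpha^{r-j}\,[q^n]z^{r-j}.
\]
For $1\le i\le r$ we have
$[q^n]z^{i-1}=\frac{i-1}{n+i-1}[q^n]z^i\le\frac rn[q^n]z^i$. The last sum is
therefore at most
\[
2\alpha^r\binom{n+r-1}{r-1}
\left(\Bigl(1+\frac{\lambda r}{\alpha n}\Bigr)^r-1\right).
\]
Multiplying \eqref{eq:majorant} by $w$ replaces $\alpha^r$ in this bound by
$\alpha^{r-1}$. The coefficients of $u^rq^n$ in $H$ and $wH$ are the two cases of
\eqref{eq:m}. Finally $n\ge N/3$ and $36/\alpha<46$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Put $n_j=\lfloor(N-j)/2\rfloor$ and $w_j=\alpha^j\binom{n_j+j-1}{j-1}$, so that
$w_j\le m(N,j)\le3w_j$. Since $n_{j-1}\le n_j+1$, for $2\le j\le N/4$ we have
\[
\frac{w_{j-1}}{w_j}\le\frac{j-1}{\alpha(n_j+1)}\le\frac{8j}{3\alpha N}<0.85.
\]
Summing a geometric series gives, for $r\le N/4$,
\[
\sum_{j=1}^rm(N,j)=\bigl(1+O(r/N)\bigr)\,m(N,r).
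\]
Also $b_\delta(N,0)=0$. Lemma~\ref{lem:coeff} now yields
\[
\frac{B_\delta(N,r)}{m(N,r)}
=1+O\!\left(\frac rN+\exp\frac{46(\delta+1)r^2}{N}-1\right),
\]
with an absolute implied constant. Take $\delta=\lfloor140(\log N)^2\rfloor$. Then
Theorem~\ref{thm:main} gives \eqref{eq:wide}. If $r\le\sqrt N/\log N$, the
argument of the exponential is bounded, so the error is $O(r^2(\log N)^2/N)$. For
$\delta=0$ the error in this range is $O(r^2/N)$, which tends to zero. Dividing
the two estimates gives \eqref{eq:uniform}.
\end{proof}

\begin{remark}[Fixed depth]
The recursion $c_j=c_{j-1}-c_{j-2}/6$ gives
\[
c_1,\ldots,c_8=1,\ \tfrac56,\ \tfrac23,\ \tfrac{19}{36},\ \tfrac5{12},\
\tfrac{71}{216},\ \tfrac7{27},\ \tfrac{265}{1296}.
\]
For fixed $r\ge2$, Theorem~\ref{thm:uniform} reads
$\dim\Zc_{N,r}\le B_0(N,r)+O_r(N^{r-2}(\log N)^2)$. If $N\equiv r\pmod2$, the
leading term is $c_r(N/2)^{r-1}/(r-1)!$. Without the cuspidal relations, $c_r$
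would be replaced by $1$.
\end{remark}

\section{Full-spark periods and the exact bound in low weight}
We use the following form of \cite[Theorem~1.1]{Lam}: if
$0\le u_1<\cdots<u_d<(k-2)/2$ and $d=\dim S_k$, then
$\rho_{u_1},\ldots,\rho_{u_d}$ form a basis of $S_k^*$. Because the indices are
arbitrary, we may choose the leading words of the relations so that they do not
overlap. The count that follows is Anick's \cite{Anick}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $Y=\{1,2,3,5\}$, and let $Y_d$ consist of its $d$ smallest elements. Let
$k=2n+2\le58$, and suppose that $d=\dim S_k$ is positive. Then $d\le4$,
$n\ge6d-1$, and $n\ne6$. Consequently every $a\in Y_d$ satisfies
\begin{equation}\label{eq:Y}
2a<n,\qquad n-a\notin Y.
\end{equation}
By Lam's theorem and \eqref{eq:ES}, $P_k$ has a basis
\[
p_{k,a}=v_av_{n-a}-v_{n-a}v_a+p'_{k,a}\qquad(a\in Y_d),
\]
where $p'_{k,a}$ is a combination of words $v_bv_{n-b}$ whose two indices are
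distinct and lie outside $Y_d$. Call the words $v_av_{n-a}$ arising in this way
\emph{forbidden}.

Give $v_1,v_2,v_3,v_5$ the scores $8,4,2,1$, and give all other letters the score
$0$. Order the words of a fixed weight and length first by total score. Break ties
lexicographically, using an order of the letters in which those indexed by $Y$
are the largest. Then $v_av_{n-a}$ is the largest word of $p_{k,a}$, and this
remains true after multiplication by words on either side. Hence the span $A'$
of the words with no forbidden factor satisfies $A'+(P)=T$.

By \eqref{eq:Y}, a forbidden word begins with a letter indexed by $Y$ and ends
with one that is not. Two occurrences of forbidden words therefore never overlap.
Inclusion--exclusion over sets of occurrences gives
\[
A'(s,t)=\sum_{j\ge0}(\OO t-\Ss' t^2)^j=\frac1{1-\OO t+\Ss' t^2},\qquad
\Ss'=\sum_{k\le58}(\dim S_k)s^k.
\]

For $k=60$ and $k=62$, the space $A'$ contains the whole weight $k$ part of $T_2$.
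Replace that part by a complement of $P_k$, and call the resulting space $A$.
Then $A+(P)=T$, and
\[
A(s,t)=A'(s,t)-(5s^{60}+4s^{62})t^2
\equiv\frac1{1-\OO t+\Ss t^2}\pmod{s^{63}},
\]
because $A'(s,t)\equiv1\pmod{s^3}$. Proposition~\ref{prop:count} with $R=P$,
followed by \eqref{eq:motivic}, proves the theorem.
\end{proof}

\end{document}
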